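\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Lipschitz estimate near the boundary for stable solutions]{Lipschitz estimate near the boundary for stable solutions to semilinear elliptic problems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
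We prove that stable solutions of $-\Delta u=f(u)$ with zero Dirichlet data cannot develop singularities near the boundary, in any dimension and for \emph{any} nonnegative $f\in C^1$. In every bounded $C^{1,1}$ domain, we bound the gradient in a neighborhood of the boundary in terms of the $L^1$ norm of the solution and the maximum of $f$ on a bounded interval. If $f$ is nondecreasing, neither the bound nor the neighborhood depends on $f$. No convexity is required of the nonlinearity or of the domain. This answers a question of Cabr\'e. The main ingredient is a universal estimate showing that stable solutions are monotone at the boundary up to an error of infinite order. It also implies that, when $f\geq0$, all nonnegative stable solutions of the Dirichlet problem in a half-space are one-dimensional, with no growth assumption.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let $f\in C^1(\R)$. We study the behavior near $\partial\Omega$ of solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of
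\begin{equation}\label{pb}
\left\{\begin{array}{cl}
-\Delta u=f(u)&\text{ in }\Omega,\\
u=0&\text{ on }\partial\Omega.
\end{array}\right.
\end{equation}
We always assume that $u$ is \emph{stable}, meaning that
\begin{equation}\label{stab}
Q(\xi):=\int\big(|\nabla\xi|^2-f'(u)\xi^2\big)\,dx\ge0\qquad\text{for all }\xi\in C^{0,1}_c(\Omega).
\end{equation}

The regularity theory for this class grew out of the questions of Brezis and V\'azquez~\cite{BV} and of Brezis~\cite{Brezis} on extremal solutions. They were settled by Cabr\'e, Figalli, Ros-Oton, and Serra~\cite{CFRS}. For $f\ge0$, these authors obtained an interior $W^{1,2+\gamma}$ estimate in all dimensions and an interior H\"older estimate for $n\le9$. They extended both to the boundary of $C^3$ domains when $f$ is also nondecreasing and convex. Erneta~\cite{E1,E2} reached $C^{1,1}$ domains and operators with variable coefficients, and his $W^{1,2+\gamma}$ estimate in half-balls does not use the convexity of $f$. More recently, Huang, Zhou, and Zou~\cite{HZZ} extended the interior theory to sign-changing nonlinearities and announced a work on the boundary case.

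The boundary estimates in \cite{CFRS,E1,E2} reproduce the interior ones. In particular, they give boundedness only for $n\le9$. In the interior this restriction is necessary, since $-2\log|x|$ is a stable solution for $n\ge10$. At the boundary one may hope for more. In a smooth uniformly convex domain, the moving planes method shows that positive solutions increase in a cone of inward directions near $\partial\Omega$, and hence are bounded there by their $L^1$ norm; see \cite{GNN,FLN}. Minimizers of several geometric problems are also regular near the boundary in every dimension~\cite{HS,SU}. In \cite[Open Problem~2]{Survey}, Cabr\'e asked whether stable solutions in nonconvex domains of $\R^n$, $n\ge3$, satisfy a priori bounds in a neighborhood of the boundary, for all nonnegative nonlinearities or at least for a large class of them. To our knowledge, for $n\ge10$ no such $L^\infty$ bound for general nonlinearities has appeared in the literature.

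Here we answer this question affirmatively, in every dimension and for every nonnegative $f\in C^1$. Moreover, we bound the gradient. Thus, near the boundary, the exponent $2+\gamma$ in the energy estimates of \cite{CFRS,E1} for the Laplacian can be replaced by $\infty$. We do not treat variable coefficients.

\subsection{Main results}
We write $d(x)=\operatorname{dist}(x,\partial\Omega)$ for $x\in\Omega$.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain of class $C^{1,1}$. There are positive constants $K$, $C$, and $c$, depending only on $\Omega$, with the following property.

Let $f\in C^1(\R)$ be nonnegative and let $u\not\equiv0$ be a stable solution of \eqref{pb}. Set
\[
M=\|u\|_{L^1(\Omega)}\qquad\text{and}\qquad\Lambda=1+M^{-1}\max_{[0,KM]}f .
\]
Then
\begin{equation}\label{eq:main}
|\nabla u|+|\Delta u|\le C\Lambda M\quad\text{ and }\quad\nabla u\cdot\nabla d\ge cM\qquad\text{in }\{d<c\Lambda^{-2}\}.
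\end{equation}

If in addition $f$ is nondecreasing, then \eqref{eq:main} holds with $\Lambda=1$.
\end{theorem}

\begin{remark}
The values of $f$ on $(KM,\infty)$ play no role in the estimate. For general $f\ge0$, some dependence on $f$ is unavoidable. Indeed, the solutions for $f(t)=k(1-t)_+^2$ are stable and bounded by $1$, but their gradients blow up on $\partial\Omega$ as $k\to\infty$.
\end{remark}

By the linear theory, \eqref{eq:main} gives $W^{2,p}$ bounds near $\partial\Omega$ for all $p<\infty$. The global regularity of stable solutions is therefore a purely interior question.

As an application, let $f$ be positive and nondecreasing on $[0,\infty)$, with $f(t)/t\to\infty$ as $t\to\infty$. The minimal solutions $u_\lambda$ of \eqref{pb} with nonlinearity $\lambda f$, $0<\lambda<\lambda^\star$, are stable and bounded in $L^1(\Omega)$. They increase to the extremal solution $u^\star$; see \cite{Dupaigne}. Applying Theorem~\ref{thm:main} to $u_\lambda$ gives the following.

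\begin{corollary}
Let $\Omega\subset\R^n$ be a bounded $C^{1,1}$ domain. There is $\rho=\rho(\Omega)>0$ such that, for every $f$ as above, $u^\star$ is of class $C^{1,\alpha}$ up to the boundary in $\{d<\rho\}$, for all $\alpha<1$. In particular, its singular set stays at distance at least $\rho$ from $\partial\Omega$.
\end{corollary}

Theorem~\ref{thm:main} rests on a local estimate which takes the place of the moving planes method. Its constant does not depend on $f$ at all. We write $x=(x',x_n)$ and $u_n=\partial_{x_n}u$.

\begin{theorem}\label{thm:cone}
Let $n\geq2$ and $a\in(0,1)$. There is $\varepsilon_0=\varepsilon_0(n,a)>0$ with the following property. Let $D=\{x_n>\varphi(x')\}\cap B_2$, where
\[
\varphi\in C^{1,1}(\R^{n-1}),\qquad\varphi(0)=0,\qquad\nabla\varphi(0)=0,\qquad\|D^2\varphi\|_{L^\infty}\le\varepsilon_0.
\]
Let $f\in C^1(\R)$ be nonnegative, and let $u\in C^2(D)\cap C(\overline D)$ be a nonnegative stable solution of $-\Delta u=f(u)$ in $D$, with $u=0$ on $\{x_n=\varphi(x')\}\cap B_2$.

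Then, for every $N\ge1$,
\[
\int_{D\cap B_r}\big(a|\nabla u|-u_n\big)_+^2\,dx\le C\,r^N\|u\|_{L^1(D)}^2\qquad\text{for all }r\in(0,1),
\]
where $C=C(n,a,N)$.
\end{theorem}

Rescaling this estimate yields a classification in half-spaces.

\begin{corollary}\label{cor:half}
Let $n\ge2$ and let $f\in C^1(\R)$ be nonnegative. Every nonnegative stable solution $u\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ of $-\Delta u=f(u)$ in $\R^n_+$ which vanishes on $\partial\R^n_+$ is a function of $x_n$ alone.
\end{corollary}

Bounded positive solutions of this problem are monotone~\cite{BCN}, hence stable. For them, the conclusion was proved for $n\le11$ by Dupaigne and Farina~\cite{DF}. For results in all dimensions with convex or power nonlinearities, see \cite{CLZ,DSS,DFP}.

Let us describe the proofs. The boundary estimates in \cite{CFRS,E1} use $|\nabla u|-u_n$ as a test function in \eqref{stab}, in the spirit of Sternberg and Zumbrun~\cite{SZ}. We use instead $(a|\nabla u|-u_n)_+$, which only sees the region where $u$ fails to be monotone in a cone. Similar truncations of the tilt appear in the works of Schoen and Simon~\cite{SS} and of Bellettini~\cite{Bellettini} on minimal hypersurfaces.

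The heart of the argument takes place in a long, thin cylinder lying along the boundary. We cut each superlevel set of $u$ into vertical chords and push the low chords upwards. This variation is modeled on Brock's continuous Steiner symmetrization~\cite{Brock}. It does not change the potential energy, and so it leads to an inequality in which $f$ does not appear. The inequality says that the low part of $\{u_n<0\}$ can be cut off from the rest at a small cost. We then use stability and the sign of $f$ to show that such an almost isolated piece carries little energy. An integral version of Korevaar's gradient estimate~\cite{Korevaar} passes from $u_n^-$ to $(a|\nabla u|-u_n)_+$, and Theorem~\ref{thm:cone} follows by iteration. Finally, an $\varepsilon$-regularity argument turns the infinite order of vanishing into the pointwise bound \eqref{eq:main}.

\subsection{Outline of the article}
Section~\ref{sec:hess} contains Hessian estimates on the set where monotonicity fails. In Section~\ref{sec:cone} we prove Theorem~\ref{thm:cone} and Corollary~\ref{cor:half}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:lip}, using two known results which are stated in Appendix~\ref{app}.

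\section{Truncated Hessian estimates}\label{sec:hess}

In this section and the next, $u$ is as in Theorem~\ref{thm:cone}. Since $u$ is superharmonic, we may assume that $u>0$ in $D$. By the linear theory, $u\in W^{3,p}_{\rm loc}(D)$ for all $p<\infty$ and $u$ is $C^1$ up to the graph of $\varphi$ in $B_2$. By Hopf's lemma, $\nabla u\neq0$ on this graph.

We abbreviate $f(u)$ by $f$ and set $q=|\nabla u|$. On $\{q>0\}$ we define
\[
\nu=\frac{\nabla u}{q},\qquad\theta=\nu\cdot e_n,\qquad H=\div\nu,\qquad\A=q|\nabla\nu|=\big(|D^2u|^2-|\nabla q|^2\big)^{1/2}.
\]
Integrals involving these functions are taken over $\{q>0\}$. Note that $q|H|\le\sqrt n\,\A$. With $J_u=\Delta+f'(u)$, differentiating the equation gives
\begin{equation}\label{jacobi}
J_uu_n=0,\qquad J_uq=\A^2/q,\qquad\div(q^2\nabla\theta)=qJ_uu_n-u_nJ_uq=-\theta\A^2 .
\end{equation}
Since $q\,\partial_\nu\nu=D^2u\,\nu-u_{\nu\nu}\nu$ and $qH=\Delta u-u_{\nu\nu}$, we also have
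\begin{equation}\label{gradq}
\nabla q=-f\nu+q(\partial_\nu\nu-H\nu).
\end{equation}

Let $b=(1+a)/2$. We take $\varepsilon_0$ so small that $\theta>b$ on the graph of $\varphi$ in $B_2$. For $-1<s\le b$, set
\[
w_s=(s-\theta)_+,\qquad\xi_s=qw_s=(sq-u_n)_+ .
\]
In particular, $\xi_0=u_n^-$. The function $\xi_s$ is locally Lipschitz and vanishes near the graph, and we extend it by zero below it. By \eqref{gradq},
\begin{equation}\label{gradxi}
|\nabla\xi_s+w_sf\nu|\le C\big(q|\nabla w_s|+w_s\A\big)\le C\A\,\one_{\{\theta<s\}}\qquad\text{a.e. in }\{q>0\}.
\end{equation}

The critical set does not contribute when we integrate by parts. More precisely, let $W\in W^{1,1}_{\rm loc}(\{q>0\})$ be a vector field vanishing outside a compact subset of $D$, with $|W|\le Cq$ and bounded divergence. Then $\int_{\{q>0\}}\div W=0$. To see this, multiply $W$ by $\min\{(q/\delta-1)_+,1\}$. The resulting error is at most $C|\{\delta<q<2\delta\}|$, which tends to zero with $\delta$.

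We write $Q(\cdot,\cdot)$ for the bilinear form associated with \eqref{stab}.

\begin{lemma}\label{lem:id}
Let $-1<s'\le s\le b$ and $\eta\in C^{0,1}_c(B_2)$. Then
\begin{align}
Q(\xi_s,\xi_{s'}\eta)&=-s\int w_{s'}\A^2\eta,\label{Q1}\\
Q(\xi_s\eta)&=\int\xi_s^2|\nabla\eta|^2-s\int w_s\A^2\eta^2,\label{Q2}\\
\int w_s^2\,qf\,\eta^2&\le C\int\xi_s\big(q|\nabla w_s|+w_s\A\big)\eta^2+C\int\xi_s^2|\eta\nabla\eta|,\label{fq}
\end{align}
where $C=C(n)$.
\end{lemma}

\begin{proof}
For \eqref{Q1}, integrate the divergence of $\xi_{s'}\eta\nabla(sq-u_n)$ and use \eqref{jacobi}. Then \eqref{Q2} follows from $Q(\xi_s\eta)=Q(\xi_s,\xi_s\eta^2)+\int\xi_s^2|\nabla\eta|^2$. For \eqref{fq}, integrate the divergence of $\xi_s^2\eta^2\nu$ and use \eqref{gradxi}.
\end{proof}

\begin{lemma}\label{lem:cacc}
Let $0<s\le b$ and $\eta\in C^{0,1}_c(B_2)$. Then
\begin{align}
\int\big(q^2|\nabla w_s|^2+w_s\A^2\big)\eta^2&\le C\int\xi_s^2|\nabla\eta|^2,\label{cacc}\\
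\int w_s^2\,qf\,\eta^2+\|\xi_s\eta\|_{L^{2n/(n-1)}}^2&\le C\|\xi_s\eta\|_{L^2}\|\xi_s\nabla\eta\|_{L^2},\label{rh}\\
\|\xi_s\|_{L^2(B_1)}&\le C\|u\|_{L^1(D)},\label{apriori}
\end{align}
where $C=C(n,s)$.
\end{lemma}

\begin{proof}
Stability and \eqref{Q2} bound the second term in \eqref{cacc}. Testing the last equation in \eqref{jacobi} with $w_s\eta^2$ gives
\[
\int q^2|\nabla w_s|^2\eta^2=-2\int q^2w_s\eta\nabla w_s\cdot\nabla\eta-\int\theta w_s\A^2\eta^2,
\]
which bounds the first one.

Since $w_s\le2$, the first term in \eqref{rh} is controlled by \eqref{fq} and \eqref{cacc}. As $f\ge0$, \eqref{gradxi} then shows that
\[
\int|\nabla(\xi_s^2\eta^2)|\le C\|\xi_s\eta\|_{L^2}\|\xi_s\nabla\eta\|_{L^2}.
\]
The Sobolev inequality in $W^{1,1}$ completes the proof of \eqref{rh}.

Let $p=2n/(n-1)$ and $p_0=1/(2n+2)$. By \eqref{rh} and interpolation, for $1\le\rho<\rho'\le3/2$,
\[
\|\xi_s\|_{L^p(B_\rho)}\le\tfrac12\|\xi_s\|_{L^p(B_{\rho'})}+C(\rho'-\rho)^{-C}\|\xi_s\|_{L^{p_0}(B_{3/2})}.
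\]
Iterating, we get $\|\xi_s\|_{L^p(B_1)}\le C\|\xi_s\|_{L^{p_0}(B_{3/2})}$. Since $u$ is superharmonic, $\fint_{B_\rho(x)}q\le C\rho^{-n-1}\|u\|_{L^1(D)}$ whenever $B_{2\rho}(x)\subset D$. Summing over a Whitney covering,
\[
\int_{D\cap B_{3/2}}q^{p_0}\le C\|u\|_{L^1(D)}^{p_0}\int_{D}(x_n-\varphi(x'))^{-1/2}dx\le C\|u\|_{L^1(D)}^{p_0}.
\]
This proves \eqref{apriori}.
\end{proof}

Inequalities \eqref{Q1}--\eqref{rh} are invariant under dilations. They also hold, with the same proofs, in any ball where $u$ is a stable solution and with any unit vector in place of $e_n$.

\section{Boundary monotonicity estimate}\label{sec:cone}

In this section, constants depend only on $n$ and $a$ unless otherwise indicated. We first fix a barrier. Let $C_1=n+4$ and
\[
\zeta(t)=-C_1^{-1}\log\big(1-\lambda(1-t)_+^2\big),
\]
where $\lambda\in(0,1)$ is chosen so that $\zeta(0)=(a+b)/2$. For a small $\sigma\in(0,1)$, the function $\zeta$ is $C^{1,1}$ and nonincreasing on $[-\sigma,\infty)$, it vanishes on $[1,\infty)$, and
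\begin{equation}\label{zeta}
a\le\zeta\le b\ \text{ on }[-\sigma,\sigma],\qquad\zeta''-C_1(\zeta')^2\ge2\lambda/C_1\ \text{ on }(-\sigma,1).
\end{equation}

The next three lemmas concern a dilation of the solution, still denoted by $u$. Let $R\ge256$ and
\[
Z_k=\{|x'|<kR,\ |x_n|<k\}.
\]
We assume that the dilation of $B_2$ contains $Z_{12}$, and that the dilated graph satisfies $|\varphi|\le\sigma$ for $|x'|\le12R$. All functions are extended by zero below the graph. We set
\[
\M=\int_{Z_{11}}\xi_a^2\qquad\text{and}\qquad\Nn=\int_{Z_3}(u_n^-)^2\le\M,
\]
and we may assume that $\M>0$. Since $w_a\ge a$ on $\{\theta<0\}$, Lemma~\ref{lem:cacc} gives
\begin{equation}\label{neg}
\int_{Z_{10}\cap\{\theta<0\}}\big(q^2+\A^2+qf\big)\le C\M .
\end{equation}
Let $\eta_0\in C_c^{0,1}(Z_{11})$ be a cut-off equal to $1$ in $Z_{10}$. By \eqref{Q2}, $Q(\xi_a\eta_0)\le C\M$. Hence \eqref{Q1} and the Cauchy--Schwarz inequality for the nonnegative form $Q$ yield
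\begin{equation}\label{CS}
\int w_s\A^2\eta=-\frac1aQ(\xi_a\eta_0,\xi_s\eta)\le C\M^{1/2}Q(\xi_s\eta)^{1/2}
\end{equation}
for all $s\in(-1,0]$ and $\eta\in C^{0,1}_c(Z_{10})$.

Our first lemma uses neither stability nor the sign of $f$.

\begin{lemma}\label{lem:cut}
For every $\delta>0$ there is a set of finite perimeter $E\subset\{|x'|<4R,\ -1<x_n<9\}$ which contains $Z_3\cap\{u_n<-\delta\}$ and satisfies
\[
\int_{\partial^*E}(u_n^--\delta)_+^2\,d\hcal^{n-1}\le\frac CR\,\M .
\]
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1.} \textit{Approximation by polynomials.}

Let $Z=\{|x'|\le4R,\ -2\le x_n\le10\}$. Since $u_n>0$ on the graph and $u>0$ above it, there is $t_0>0$ such that $u_n>0$ on the compact set $Z\cap\{x_n\ge\varphi,\ u\le3t_0\}$. Let $\tilde u\in C^2(Z)$ be a smooth function of $u$ which vanishes near the graph, equals $u$ where $u\ge t_0/2$, and is at most $t_0/2$ elsewhere. Let $v$ be a polynomial close to $\tilde u$ in $C^2(Z)$. We write $o(1)$ for quantities that tend to zero as $v\to\tilde u$. In $Z$ we have
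\[
\{v\ge t_0\}\subset\{u>t_0/2\},\qquad v_n>0\ \text{ on }\{t_0\le v\le2t_0\},
\]
and $\Delta v+f(v)=o(1)$ uniformly on $\{v\ge t_0\}$.

For $|x'|<4R$ and $t>t_0$, we call a component of $\{y\in(-2,10):v(x',y)>t\}$ a \emph{chord}. We denote its endpoints by $\alpha<\beta$ and its midpoint by $m$. Note that $\alpha>-1$. We give the chord the weight $\psi(m)$, where
\[
\psi(m)=(4-m)_+^2 .
\]
Chords of nonzero weight have $\beta<9$, $v(x',\alpha)=v(x',\beta)=t$, and $t\ge2t_0$. Below, $\sum$ denotes the sum over these chords.

All the functions built from $v$ in what follows are bounded and semialgebraic. Hence they have bounded variation, they are analytic outside a finite union of submanifolds of positive codimension, and their distributional derivatives consist of an absolutely continuous part and a jump part.

\medskip\noindent\textbf{Step 2.} \textit{The first variation.}

Let $X=(\nabla'v,\frac12|\nabla v|^2)$, and consider the vector field
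\[
Y(x',t)=\sum\psi(m)\big(X(x',\alpha)-X(x',\beta)\big)
\]
in the variables $(x',t)$. Its support is compact in the variable $t\in(t_0,\infty)$. We compute its divergence.

Suppose first that $t$ is not a critical value of $v(x',\cdot)$. Set
\[
p=\nabla v(x',\alpha),\qquad\tilde p=\big(\nabla'v(x',\beta),-v_n(x',\beta)\big),
\]
so that $p_n,\tilde p_n>0$. Each endpoint $y=y(x',t)$ satisfies $\nabla y=(-\nabla'v,1)/v_n$, and therefore
\[
\div_{x',t}\big[X(x',y(x',t))\big]=(\Delta v)(x',y).
\]
Moreover, $2\nabla m=(-p',1)/p_n+(\tilde p',-1)/\tilde p_n$. Expanding the product, we find
\[
\Big(p'-\tilde p',\frac{|p|^2-|\tilde p|^2}2\Big)\cdot\nabla m=-\frac14|p-\tilde p|^2\Big(\frac1{p_n}+\frac1{\tilde p_n}\Big).
\]
Since $f(v)$ takes the same value at both endpoints, the absolutely continuous part of $\div Y$ equals
\[
\frac14\sum|\psi'(m)|\,|p-\tilde p|^2\Big(\frac1{p_n}+\frac1{\tilde p_n}\Big)
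\]
up to an error whose $L^1$ norm is at most $o(1)\int_Z|v_n|\,dx=o(1)$.

The field $Y$ can only jump when $t$ is a critical value of $v(x',\cdot)$, and there are finitely many such $t$ for each $x'$. Thus, up to an $\hcal^{n-1}$-null set, the jump set is a finite union of disjoint analytic graphs $t=\tau(x')$ over open sets. Fix one of them and put
\[
\ell(y)=\tfrac12\big|\nabla v(x',y)-(\nabla\tau(x'),0)\big|^2 .
\]
Then $X(x',y)\cdot(-\nabla\tau,1)=\ell(y)-\frac12|\nabla\tau|^2$. For a.e.\ $x'$, every critical point $z$ of $v(x',\cdot)$ with value $\tau(x')$ lies on an analytic branch $z(x')$ of critical points. Differentiating $v(x',z(x'))=\tau(x')$, we get $\ell(z)=0$.

As $t\uparrow\tau$, each chord shrinks to a component $[\alpha,\beta]$ of $\{v(x',\cdot)\ge\tau\}$, with midpoint $m$. If this component is a point, it does not contribute to the jump. Otherwise it is divided, at critical points, into intervals which are the limits of chords as $t\downarrow\tau$. Let $m_-\le m\le m_+$ be the midpoints of the lowest and of the highest of these intervals. Since $\ell$ vanishes at the points of division, this component contributes to the jump part of $\div Y$ the measure
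\[
\Big\{\big(\psi(m_-)-\psi(m)\big)\ell(\alpha)+\big(\psi(m)-\psi(m_+)\big)\ell(\beta)\Big\}\,dx' .
\]
Both terms are nonnegative, because $\psi$ is nonincreasing.

Let $\chi(x')=\min\{(4-|x'|/R)_+,1\}$ and
\[
\begin{split}
\Dd:={}&\frac14\iint\chi^2\sum|\psi'(m)|\,|p-\tilde p|^2\Big(\frac1{p_n}+\frac1{\tilde p_n}\Big)dx'dt\\
&+\sum_{\rm jumps}\int\chi^2\big(\psi(m)-\psi(m_+)\big)\ell(\beta)\,dx' .
\end{split}
\]
Let $U$ be the set of interior points of $Z$ where $v>t_0$ and $v_n<0$. Every $x\in U$ is the upper endpoint of a chord, and in these coordinates $dx'dt=\tilde p_n\,dx$. Hence, for $v$ close to $\tilde u$,
\begin{equation}\label{mass}
\iint\sum\tilde p_n\,dx'dt\le\int_Uv_n^2\,dx\le2\M .
\end{equation}
Testing $\div Y$ with $\chi^2$, and using $\psi^2\le C|\psi'|$ and \eqref{mass}, we obtain
\[
\Dd\le\frac2R\iint\chi\sum\psi(m)|p-\tilde p|\,dx'dt+o(1)\le\frac CR(\Dd\M)^{1/2}+o(1).
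\]
Therefore $\Dd\le CR^{-2}\M$ if $v$ is close enough to $\tilde u$.

\medskip\noindent\textbf{Step 3.} \textit{Conclusion.}

For $x\in U$, let $m(x)=\frac12\big(x_n+\alpha(x',v(x))\big)$ be the midpoint of the chord ending at $x$, and let $\Psi(x)=\psi(m(x))$. Where $\Psi>0$ and away from the jumps, $\nabla_xm=(\tilde p'-p',p_n-\tilde p_n)/(2p_n)$. Using $\tilde p_n/p_n\le1+|p-\tilde p|/p_n$, we get
\[
\begin{split}
\int_U\chi^2v_n^2|\nabla\Psi|\,dx&\le\iint\chi^2\sum|\psi'(m)|\Big(|p-\tilde p|+\frac{|p-\tilde p|^2}{p_n}\Big)dx'dt\\
&\le C(\Dd\M)^{1/2}+C\Dd .
\end{split}
\]
The jumps of $\Psi$ lie on the hypersurfaces $\{v(x)=\tau(x')\}\cap U$ and have size $\psi(m)-\psi(m_+)$. On such a hypersurface $|v_n|\le\sqrt{2\ell(\beta)}$, so that
\[
v_n^2\,d\hcal^{n-1}=|v_n|\sqrt{2\ell(\beta)}\,dx'\le2\ell(\beta)\,dx' .
\]
Thus the jumps contribute at most $2\Dd$. Since $|\nabla\chi|\le1/R$, we conclude that
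\[
\int_Uv_n^2\,|D(\chi^2\Psi)|\le CR^{-1}\M .
\]

By the coarea formula, there is $s\in(0,1)$ such that $E=\{x\in U:\chi^2\Psi>s\}$ satisfies $\int_{U\cap\partial^*E}v_n^2\,d\hcal^{n-1}\le CR^{-1}\M$. The set $E$ is bounded and semialgebraic, so it has finite perimeter. On $\partial E\setminus U$ we have $v_n=0$. On $U\cap Z_3$ we have $m<3$, so $U\cap Z_3\subset E$. The lemma follows by taking $v$ such that, in addition, $|v_n-\tilde u_n|<\delta$.
\end{proof}

Next we use stability to show that $E$ carries a small part of the energy.

\begin{lemma}\label{lem:neg}
We have $\Nn\le C(\log R)^{-1/12}\M$.
\end{lemma}

\begin{proof}
Let $J=\lfloor\log_2R\rfloor$, $\kappa=J^{-1/3}\le1/2$, and $\omega=\xi_{-\kappa}\le u_n^-$. Let $E$ be given by Lemma~\ref{lem:cut}, with $\delta$ so small that $\delta^2|Z_{10}|\le R^{-2}\M$.

\medskip\noindent\textbf{Step 1.} \textit{We construct $g\in C_c^\infty(Z_{10})$, with $0\le g\le1$, such that}
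\begin{equation}\label{g}
\int\omega^2|\nabla g|^2+\int\omega^2|g-\one_E|\le C\kappa\M .
\end{equation}

If $e\in B_\kappa(e_n)$, then $\nu\cdot e<0$ on $\{\omega>0\}$. Since $f\ge0$, \eqref{gradxi} gives the one-sided bound
\begin{equation}\label{oneside}
\partial_e\omega\ge-h,\qquad\text{where }h=C\A\,\one_{\{\theta<0\}}.
\end{equation}
By \eqref{neg}, $\int_{Z_{10}}h^2\le C\M$.

Let $1/R\le\tau\le1/2$. For a.e.\ $x$ with $\one_E(x+\tau e)\ne\one_E(x)$, the segment $[x,x+\tau e]$ lies in $Z_{10}$ and contains a point $z\in\partial^*E$. Then
\[
\omega(x)\le(u_n^-(z)-\delta)_++\delta+\int_0^\tau h(x+te)\,dt .
\]
We square this inequality and integrate it in $x$. By Lemma~\ref{lem:cut},
\begin{equation}\label{shift}
\int\omega^2(x)|\one_E(x+\tau e)-\one_E(x)|\,dx\le C\Big(\frac\tau R+\frac1{R^2}+\tau^2\Big)\M\le C\tau^2\M .
\end{equation}

Let $\varrho\in C_c^\infty(B_\kappa(e_n))$ be a probability density with $\|\nabla\varrho\|_{L^1}\le C/\kappa$. Set
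\[
g_j(x)=\int\varrho(e)\one_E(x+2^{-j}e)\,de\qquad\text{and}\qquad g=\frac1J\sum_{j=1}^Jg_j .
\]
Since $\nabla g_j(x)=-2^j\int\nabla\varrho(e)\big(\one_E(x+2^{-j}e)-\one_E(x)\big)de$, from \eqref{shift} we get
\[
|\nabla g_j|\le\frac{C2^j}\kappa,\qquad\int\omega^2|\nabla g_j|\le\frac{C2^{-j}}\kappa\M,\qquad\int\omega^2|g_j-\one_E|\le C4^{-j}\M .
\]
Hence $\int\omega^2|g-\one_E|\le C\M/J$, and
\[
\int\omega^2|\nabla g|^2\le\frac2{J^2}\sum_{i\le j}\int\omega^2|\nabla g_i||\nabla g_j|\le\frac{C\M}{\kappa^2J^2}\sum_{i\le j}2^{i-j}\le\frac{C\M}{\kappa^2J}=C\kappa\M .
\]

\medskip\noindent\textbf{Step 2.} \textit{Conclusion.}

By \eqref{Q2}, \eqref{neg}, and \eqref{g}, we have $Q(\omega g)\le C\kappa\M$. Then \eqref{CS} gives $\int g\,w_{-\kappa}\A^2\le C\kappa^{1/2}\M$, and so
\[
\int g\,\omega\A\le\Big(\int g\,w_{-\kappa}\A^2\Big)^{1/2}\Big(\int g\,w_{-\kappa}q^2\Big)^{1/2}\le C\kappa^{1/4}\M .
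\]
On the support of $g\omega$ we have $0\le x_n+1\le11$. Thus, by \eqref{oneside} with $e=e_n$,
\[
\int g\,\omega^2=-\int(x_n+1)\,\partial_n(g\,\omega^2)\le C\int\omega^2|\nabla g|+C\int g\,\omega\A\le C\kappa^{1/4}\M .
\]
Since $\omega\le\delta$ in $Z_3\setminus E$, using \eqref{g} once more we deduce $\int_{Z_3}\omega^2\le C\kappa^{1/4}\M$. Finally, $u_n^-\le\omega+\kappa q\one_{\{\theta<0\}}$ and $\kappa^{1/4}=J^{-1/12}$.
\end{proof}

We now pass from $u_n^-$ to $\xi_a$.

\begin{lemma}\label{lem:kor}
For every integer $k\ge2$,
\[
\int_{Z_\sigma}\xi_a^2\le C_k\,\Nn^{1/4}\M^{3/4}+C_kR^{-2k}\int_{Z_2}\xi_b^2,
\]
where $C_k=C(n,a,k)$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1.} \textit{We prove that}
\begin{equation}\label{err}
\int_{Z_2}\theta^-\big(\A^2+qf+q^2\big)\le C\Nn^{1/4}\M^{3/4}.
\end{equation}

Let $\eta_1\in C_c^{0,1}(Z_3)$ be a cut-off equal to $1$ in $Z_2$. By \eqref{Q2} with $s=0$, $Q(u_n^-\eta_1)\le C\Nn$. Hence \eqref{CS} gives $\int_{Z_2}\theta^-\A^2\le C(\Nn\M)^{1/2}$. By \eqref{neg}, the same bound holds for $\int_{Z_2}\theta^-q^2$. By \eqref{fq} with $s=0$ and \eqref{neg}, it also holds for $\int_{Z_2}(\theta^-)^2qf$. The Cauchy--Schwarz inequality and \eqref{neg} then give $\int_{Z_2}\theta^-qf\le C\Nn^{1/4}\M^{3/4}$. Since $\Nn\le\M$, \eqref{err} follows.

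\medskip\noindent\textbf{Step 2.} \textit{Conclusion.}

Let $\zeta=\zeta(x_n)$ be the barrier in \eqref{zeta} and let $w=(\zeta-\theta)_+\le2$. This function vanishes near the graph. For $\eta\in C^{0,1}_c(Z_2)$ with $0\le\eta\le1$, \eqref{jacobi} and an integration by parts give
\begin{align*}
\int q^2\nabla\theta\cdot\nabla(w\eta^2)&=\int\theta\A^2w\eta^2,\\
\int q^2\zeta'\partial_n(w\eta^2)&=-\int(\zeta''q^2+2\zeta'q\,\partial_nq)\,w\eta^2 .
\end{align*}
On $\{w>0\}$ we have $\nabla w=\zeta'e_n-\nabla\theta$. There, by \eqref{gradq},
\[
\partial_nq=-f\theta+q(\partial_\nu\theta-H\theta)=-f\theta+q(\zeta'\theta-\partial_\nu w-H\theta).
\]
Subtracting the two identities, we find
\begin{equation}\label{korid}
\int q^2\big(\nabla w\cdot\nabla(w\eta^2)-2\zeta'w\eta^2\partial_\nu w\big)+\int(\zeta''q^2+\theta S)\,w\eta^2=0,
\end{equation}
where $S=\A^2+2|\zeta'|qf+2(\zeta')^2q^2-2\zeta'q^2H$. Since $f\ge0$,
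\[
-n(\zeta')^2q^2\le S\le C(\A^2+qf+q^2).
\]
Completing the square, we see that the first integrand in \eqref{korid} is at least $-2q^2w^2|\nabla\eta|^2-4(\zeta')^2q^2w\eta^2$. Hence \eqref{zeta}, \eqref{err}, and $w^2\le2w$ yield
\begin{equation}\label{kor2}
\int_{\{x_n<1\}}q^2w^2\eta^2\le C\int q^2w^2|\nabla\eta|^2+C\Nn^{1/4}\M^{3/4}.
\end{equation}

Take $\eta=\chi_1(x')^k\chi_2(x_n)$, where $\chi_1=1$ for $|x'|\le R$, $|\nabla\chi_1|\le2/R$, and $\chi_2=1$ on $[-1,1]$. In $\{x_n\ge1\}$ we have $qw=u_n^-$, so this region contributes at most $C_k\Nn$ to the right-hand side of \eqref{kor2}. In $\{|x_n|<1\}$, Young's inequality gives
\[
C|\nabla\eta|^2\le C_kR^{-2}\chi_1^{2k-2}\le\tfrac12\eta^2+C_kR^{-2k}.
\]
We absorb the first term into the left-hand side. The lemma follows, since $qw\le\xi_b$ everywhere and $qw\ge\xi_a$ in $Z_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
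We return to the original scale and normalize $\|u\|_{L^1(D)}=1$. Let
\[
\Phi(r)=\int_{\{|x'|<\sqrt r,\ |x_n|<r\}}\xi_a^2 .
\]
Take $\varepsilon_0\le\sigma/72$. For $r$ small, the function $u(r\,\cdot)$ satisfies the assumptions of the previous lemmas with $R=r^{-1/2}$. Lemmas~\ref{lem:neg} and~\ref{lem:kor}, together with \eqref{apriori} for $s=b$, give
\[
\Phi(\sigma^2r)\le C_k|\log r|^{-1/48}\,\Phi(121r)+C_kr^k .
\]
Thus there is $r_k=r_k(n,a)>0$ such that $\Phi_k(r):=r^{-k}\Phi(r)$ satisfies
\[
\Phi_k(\sigma^2r)\le\tfrac12\Phi_k(121r)+C_k\qquad\text{for all }r\le r_k .
\]
By \eqref{apriori}, $\Phi\le C$ on $(0,1/2]$. Iterating, we conclude that $\Phi_k\le C(n,a,k)$ on $(0,1/2]$. Since $k$ is arbitrary, this and \eqref{apriori} prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
Let $G$ be the Green function of $\R^n_+$. The Riesz representation gives $u=\mu x_n+\int G(\cdot,y)f(u(y))\,dy$ for some $\mu\ge0$, with $\int f(u)\,y_n(1+|y|)^{-n}dy<\infty$. Since
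\[
\int_{B_R^+}G(x,y)\,dx\le CR^{n+1}y_n(R+|y|)^{-n},
\]
we have $\|u(R\,\cdot)\|_{L^1(B_2^+)}=O(R)$ as $R\to\infty$. Fix $\rho>0$ and $a\in(0,1)$. Theorem~\ref{thm:cone}, applied to $u(R\,\cdot)$ with $r=\rho/R$ and $N=n+1$, gives
\[
\int_{B_\rho^+}(a|\nabla u|-u_n)_+^2=O(R^{-1}).
\]
Hence $u_n\ge a|\nabla u|$ in $\R^n_+$ for every $a<1$, that is, $\nabla'u\equiv0$.
\end{proof}

\section{Boundary $W^{1,\infty}$ estimate}\label{sec:lip}

Let $\Omega$, $f$, and $u$ be as in Theorem~\ref{thm:main}. Replacing $u$ by $u/M$ and $f$ by $f(M\,\cdot)/M$, we assume that $\|u\|_{L^1(\Omega)}=1$. Constants now depend on $\Omega$.

For $y\in\partial\Omega$, let $\nn_y$ be the inner unit normal and set
\[
\xi^y=\big(\tfrac12|\nabla u|-\nn_y\cdot\nabla u\big)_+,\qquad W_r(y)=B_r(y+4r\nn_y).
\]
By Theorem~\ref{thm:cone}, rescaled, there is $r_0=r_0(\Omega)\in(0,1)$ such that
\begin{equation}\label{flat}
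\|\xi^y\|_{L^2(\Omega\cap B_{10r}(y))}\le C_Nr^N\qquad\text{for all }r\le r_0\text{ and all }N.
\end{equation}
We take $r_0$ so small that, for $s\le10r_0$, $y$ is the only boundary point closest to $y+s\nn_y$. By the definition of $\xi^y$,
\begin{equation}\label{dir}
\partial_eu\ge-\xi^y\qquad\text{for all }e\in B_{1/2}(\nn_y).
\end{equation}
In particular, for every $t\in\R$ we have $\frac{d}{dr}\fint_{W_r(y)}(u-t)_+\ge-4\fint_{W_r(y)}\xi^y\ge-Cr$. Therefore
\begin{equation}\label{chain}
\fint_{W_s(y)}(u-t)_+\le\fint_{W_r(y)}(u-t)_++Cr^2\qquad\text{for }s\le r\le r_0.
\end{equation}

We first show that $\xi^y$ controls the part of $f(u)$ coming from large values of $u$.

\begin{lemma}\label{lem:source}
Let $B_{2s}(x_0)\subset\Omega$ with $s\le1$, and let $t\in\R$ and $\delta>0$. Assume that $\fint_{B_s(x_0)}(u-t)_+\le8^{-n}\delta$.

Then, for every $y\in\partial\Omega$,
\[
\int_{B_{s/8}(x_0)\cap\{u>t+3\delta\}}f(u)\le Cs^{-L}\|\xi^y\|_{L^2(B_s(x_0))}^\vartheta,
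\]
where $L$ and $\vartheta$ are positive dimensional constants and $C=C(n,\delta)$.
\end{lemma}

\begin{proof}
All balls are centered at $x_0$ unless otherwise stated. For $x\in B_{s/4}$ and $e\in B_{1/2}(\nn_y)$, \eqref{dir} gives
\[
u(x)\le u(x+se/4)+\int_0^{s/4}\xi^y(x+\tau e)\,d\tau .
\]
The average in $e$ of the first term on the right is at most $t+\delta$. Integrating in $x$, we see that $S=B_{s/4}\cap\{u>t+2\delta\}$ has measure $|S|\le\delta^{-1}\int_{B_s}\xi^y$.

Let $\eta\in C_c^\infty(B_{s/4})$ be a cut-off equal to $1$ in $B_{s/8}$. We test the equation with $\min\{(u-t-2\delta)_+/\delta,1\}\eta$. By H\"older's inequality and Proposition~\ref{prop:cfrs}, rescaled,
\[
\int_{B_{s/8}\cap\{u>t+3\delta\}}f(u)\le C\int_S\big(|\nabla u|^2+s^{-1}|\nabla u|\big)\le Cs^{-L}|S|^{\gamma/(2+\gamma)}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:eps}
Let $t\ge0$, $\delta>0$, $r_1\in(0,r_0]$, and $\Lambda\ge1$. Assume that $f\le\Lambda$ on $[0,t+3\delta]$ and that
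\begin{equation}\label{hyp}
\fint_{W_r(y)}(u-t)_+\le8^{-n}\delta\qquad\text{for all }y\in\partial\Omega\text{ and }r\le r_1 .
\end{equation}

Then \eqref{eq:main} holds, with $C$ and $c$ depending only on $\Omega$, $\delta$, and $r_1$.
\end{proposition}

\begin{proof}
In this proof, constants may also depend on $\delta$ and $r_1$. Fix $N=(L+n+1)/\vartheta$, and let $c_0$ be the constant in \eqref{hopf}. We will choose small constants $\varepsilon$, $r_2$, and $c$, in this order.

\medskip\noindent\textbf{Step 1.} \textit{Decomposition of $u$.}

A point at distance $4s\le4r_1$ from $\partial\Omega$ is the center of a ball $W_s(y)$. We apply Lemma~\ref{lem:source} and \eqref{flat} in these balls and sum over a Whitney covering. It follows that $g:=f(u)\one_{\{u>t+3\delta\}}\one_{\{d<r_2\}}$, with $r_2\le r_1$, satisfies
\begin{equation}\label{gsmall}
\int_{\{d<r\}}g\le Cr^{n+1}\ \text{ for all }r>0,\qquad\text{and hence}\qquad\int_\Omega g\,d^{1-n}\le Cr_2,
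\end{equation}
with $C$ independent of $r_2$.

Let $G$ be the Green operator of $\Omega$ and write $u=v+Gg$, where $v=G(f(u)-g)$. If $r_2$ is small, then $1/2\le\|v\|_{L^1(\Omega)}\le1$, and so $v\ge c_0d/2$ by \eqref{hopf}. Also, $0\le-\Delta v\le\Lambda$ in $\{d<r_2\}$. By the boundary $W^{2,p}$ estimates, the $C^{1,1/2}$ norm of $v$ in $\{d<r_2/2\}$ is at most $C(r_2)\Lambda$.

Let $x_0=y+4r\nn_y$ with $y\in\partial\Omega$ and $r\le c\Lambda^{-2}$. We have $\nabla v(y)=\mu\nn_y$, where $c_0/2\le\mu\le C(r_2)\Lambda$. For $c$ small,
\begin{equation}\label{vclose}
v+|\nabla v-\mu\nn_y|\le\varepsilon/2\qquad\text{in }B_r(x_0).
\end{equation}

\medskip\noindent\textbf{Step 2.} \textit{Let $s_j=8^{-j}r$ and $B^j=B_{s_j}(x_0)$. We prove that, for all $j\ge0$,}
\begin{equation}\label{ind}
\|\xi^y\|_{L^2(B^j)}\le s_j^N,\qquad\int_{B^j}g\le s_j^n,
\end{equation}
\textit{and}
\begin{equation}\label{uclose}
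\fint_{B^j}\big(u+|\nabla u-\mu\nn_y|\big)\le\varepsilon .
\end{equation}

For $j=0$ and $c$ small, \eqref{ind} follows from \eqref{flat}, with exponent $N+1$, and from \eqref{gsmall}. Assume that \eqref{ind} holds up to the index $j$. Outside $B^0$ we have $d(z)\le5|z-x_0|$. Hence, by \eqref{green} and \eqref{gsmall},
\[
\begin{split}
\fint_{B^j}\big(Gg+|\nabla Gg|\big)&\le C\int_\Omega\frac{g(z)\,dz}{(s_j+|z-x_0|)^{n-1}}\\
&\le C\int_\Omega g\,d^{1-n}+C\sum_{i\le j}s_i^{1-n}\int_{B^i}g\le C(r_2+r).
\end{split}
\]
This is at most $\varepsilon/2$ if $r_2$ and $c$ are small. Together with \eqref{vclose}, it gives \eqref{uclose} for the index $j$.

The function $\xi^y$ vanishes wherever $|\nabla u-\mu\nn_y|\le\mu/3$. Thus \eqref{uclose} implies $|\{\xi^y>0\}\cap B^j|\le C\varepsilon s_j^n$. By H\"older's inequality and \eqref{rh}, every $\eta\in C_c^{0,1}(B^j)$ satisfies
\[
\|\xi^y\eta\|_{L^2}^2\le C\varepsilon^{1/n}s_j\,\|\xi^y\eta\|_{L^2}\|\xi^y\nabla\eta\|_{L^2}.
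\]
Therefore, if $\varepsilon$ is small,
\[
\|\xi^y\|_{L^2(B^{j+1})}\le C\varepsilon^{1/n}\|\xi^y\|_{L^2(B^j)}\le s_{j+1}^N .
\]
We also require $\varepsilon\le8^{-n}\delta$. Then \eqref{uclose} allows us to apply Lemma~\ref{lem:source} in $B^j$. For $c$ small, it gives
\[
\int_{B^{j+1}}g\le Cs_j^{N\vartheta-L}=Cs_j^{n+1}\le s_{j+1}^n .
\]
This completes the induction.

\medskip\noindent\textbf{Step 3.} \textit{Conclusion.}

Letting $j\to\infty$ in \eqref{uclose}, we obtain $u(x_0)\le\varepsilon\le\delta$ and $|\nabla u(x_0)-\mu\nn_y|\le\varepsilon$. Hence $|\Delta u(x_0)|\le\Lambda$ and $|\nabla u(x_0)|\le C\Lambda$. Since $\nabla d(x_0)=\nn_y$, taking $\varepsilon\le c_0/4$ we also get $\nabla u(x_0)\cdot\nabla d(x_0)\ge c_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\noindent\textbf{Step 1.} \textit{The general case.}

By \eqref{chain} with $r=r_0$, assumption \eqref{hyp} holds with $t=0$, $r_1=r_0$, and some $\delta=\delta(\Omega)$. Proposition~\ref{prop:eps} gives the first assertion of the theorem, with $K=3\delta$.

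\medskip\noindent\textbf{Step 2.} \textit{We prove that, if $f$ is nondecreasing, then}
\begin{equation}\label{lower}
\int_{\Omega\cap B_r(y)}\big(c_0/8-\nn_y\cdot\nabla u\big)_+\le C_Nr^N
\end{equation}
\textit{for all $y\in\partial\Omega$, all $N$, and all $r\le c(\Omega)$.}

We may assume that $y=0$ and $\nn_y=e_n$. Let $h=f'(u)u_n^-\ge0$. Let $x\in\Omega$ be close to $0$, let $d(x)=4s$, and let $y'$ be the boundary point closest to $x$. Since $|\nn_{y'}-e_n|<1/2$, we have $u_n^-\le\xi^{y'}$.

Take a cut-off $\eta\in C_c^\infty(B_{2s}(x))$ equal to $1$ in $B_s(x)$. By \eqref{Q2}, $Q(u_n^-\eta)=\int(u_n^-)^2|\nabla\eta|^2$. As $f'\ge0$, we also have $Q(\eta)\le\int|\nabla\eta|^2$. The Cauchy--Schwarz inequality for $Q$ and \eqref{flat} give
\[
\int h\eta^2=-\int u_n^-\eta\Delta\eta-Q(u_n^-\eta,\eta)\le Cs^{n/2-2}\|u_n^-\|_{L^2(B_{2s}(x))}\le C_Ns^N .
\]
Summing over a Whitney covering, $\int_{\Omega\cap B_{2r}}(h+u_n^-)\le C_Nr^N$ for $r$ small.

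By \eqref{hopf}, $|\nabla u|\ge c_0$ on $\partial\Omega$. Thus $w=(c_0/2-u_n)_+$ vanishes near $\partial\Omega\cap B_{2r}$. Extend $w$, $h$, and $u_n^-$ by zero outside $\Omega$. Then $w\le c_0/2+u_n^-$ and, by Kato's inequality, $\Delta w\ge-h$ in $B_{2r}$. There is a dimensional constant $\lambda\in(0,1)$ such that $|B_r(x)\cap\Omega|\le\frac34|B_r|$ for all $x\in B_{\lambda r}$, if $r$ is small. For these points, the mean value inequality gives
\[
w(x)\le\frac{3c_0}8+\fint_{B_r(x)}u_n^-+Cr\int_{B_r(x)}|x-z|^{1-n}h(z)\,dz .
\]
In $\Omega$ we have $(w-3c_0/8)_+=(c_0/8-u_n)_+$. Integrating over $B_{\lambda r}$, we obtain \eqref{lower}.

\medskip\noindent\textbf{Step 3.} \textit{Conclusion for nondecreasing $f$.}

By \eqref{hopf}, $\int_\Omega f(u)\,d\le C$ and $\|u\|_{L^{1+1/n}(\Omega)}\le C$. In particular, $f(0)\le C$. Let $\Lambda_0=\Lambda_0(\Omega)>\max\{1,f(0)\}$ be a large constant to be chosen, and set
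\[
t^*=\sup\{s\ge0:f(s)\le\Lambda_0\}.
\]
If $t^*=\infty$, the result follows from Step~1. Otherwise, for $r_1$ small, let $\delta=c_0r_1/24$ and $t=t^*-3\delta$.

We integrate $\nn_y\cdot\nabla u$ along the segments $[x,x+r_1\nn_y]$ with $x\in W_{r_1}(y)$. By \eqref{lower} and \eqref{chain}, for all $r\le r_1$,
\[
\fint_{W_r(y)}(u-t)_+\le\fint_{B_{r_1}(y+5r_1\nn_y)}(u-t^*)_++Cr_1^2 .
\]
Fix $r_1=r_1(\Omega)$ so that $Cr_1^2\le8^{-n}\delta/2$. We have $|\{u>t^*\}\cap\{d>r_1\}|\le C/(\Lambda_0r_1)$. By H\"older's inequality, we can thus fix $\Lambda_0$ so that the average on the right is also at most $8^{-n}\delta/2$. Then \eqref{hyp} holds. Since $u\ge c_0d>\delta$ in $W_{r_1}(y)$, it forces $t>0$.

Proposition~\ref{prop:eps} now applies with $\Lambda=\Lambda_0$. As $\delta$, $r_1$, and $\Lambda_0$ depend only on $\Omega$, the proof is complete.
\end{proof}

\appendix

\section{Two known estimates}\label{app}

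The first result is the interior energy estimate of Cabr\'e, Figalli, Ros-Oton, and Serra.

\begin{proposition}[{\cite[Theorem~1.2]{CFRS}}]\label{prop:cfrs}
Let $u\in C^2(B_1)$ be a stable solution of $-\Delta u=f(u)$ in $B_1\subset\R^n$, with $f$ locally Lipschitz and nonnegative.

Then $\|\nabla u\|_{L^{2+\gamma}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$, where $\gamma>0$ and $C$ depend only on $n$.
\end{proposition}

The second one collects classical bounds for the Green function; see \cite{GW,Zhao,CZ}.

\begin{proposition}
The Green function of a bounded $C^{1,1}$ domain $\Omega\subset\R^n$, $n\ge2$, satisfies
\begin{equation}\label{green}
\frac{d(x)d(z)}C\le G(x,z)\le\frac{C\,d(z)}{|x-z|^{n-1}},\qquad|\nabla_xG(x,z)|\le\frac C{|x-z|^{n-1}},
\end{equation}
where $C=C(\Omega)$. Consequently, there is $c_0=c_0(\Omega)>0$ such that, for all bounded $g\ge0$,
\begin{equation}\label{hopf}
\|Gg\|_{L^{1+1/n}(\Omega)}\le C\int_\Omega g\,d\le C'\|Gg\|_{L^1(\Omega)}\quad\text{ and }\quad Gg\ge c_0\|Gg\|_{L^1(\Omega)}\,d .
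\end{equation}
\end{proposition}

\end{document}
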